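\documentclass[a4paper,11pt]{amsart}
\usepackage{geometry,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape(\roman*)}}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\newtheorem*{teo*}{Informal Statement}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{quest}{Question}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[teo]{Remark}

\title[Conservative partially hyperbolic flows in dimension four]{Surgery on conservative partially hyperbolic flows in dimension four}
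\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Partially hyperbolic flows, volume preserving flows, 4-manifolds, surgery, classification.}

\begin{document}

\begin{abstract}
We show that $S^1\times S^3$ carries a smooth volume preserving partially hyperbolic flow, and hence a stably ergodic partially hyperbolic diffeomorphism. More generally, every finitely presented group is, up to a free factor, the fundamental group of a closed $4$-manifold with such a flow. Both results come from a local surgery which kills the homotopy class of a periodic orbit while preserving volume and partial hyperbolicity. Thus the topological restrictions behind the classification of partially hyperbolic diffeomorphisms in dimension $3$ fail for flows in dimension $4$, even for transitive ones.
\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

Pujals proposed to classify the transitive partially hyperbolic diffeomorphisms of $3$-manifolds by comparing them with Anosov systems \cite{BW}. His conjecture turned out to be false as stated (see \cite{BGHP}). Barthelm\'e, Fenley and Potrie \cite{BFP} then showed that the counterexamples are still modeled on self orbit equivalences of Anosov flows. They called such maps \emph{collapsed Anosov flows}, and asked whether anything else exists when the fundamental group is not virtually solvable. Fenley and Potrie \cite{FP} proved that nothing else exists among chain transitive diffeomorphisms, and they announce joint work with Hammerlindl which removes that assumption.

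The next case for this program is that of flows in dimension $4$. Transversally to the orbits, one has the same linear algebra as for a diffeomorphism in dimension $3$: three invariant lines, of which one is expanded and one is contracted. The three-dimensional theory is precisely the case of flows with a global cross section. It starts from the theorem of Burago and Ivanov \cite{BI}, which forces the manifold to be aspherical. The standard partially hyperbolic flows in dimension $4$, namely suspensions and circle extensions of Anosov flows, do live on aspherical manifolds, and their fundamental groups grow exponentially, like those of $3$-manifolds with Anosov flows \cite{PT}.

One could therefore hope to extend the classification to these flows, at least when they are transitive or preserve volume. We show that its topological conclusions all fail.

\begin{teo*}
The homotopy class of a periodic orbit of a volume preserving partially hyperbolic flow in dimension $4$ can be killed by a local surgery, at the cost of adding one handle to the manifold. Such flows exist on $S^1\times S^3$, and on manifolds whose fundamental group is arbitrary up to a free factor.
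\end{teo*}

Precise statements are given in Theorems \ref{teo.surgery}, \ref{teo.sphere} and \ref{teo.groups}. We know of no earlier volume preserving or transitive example on $S^1\times S^3$, even among diffeomorphisms.

The idea of the surgery is the following. Near a periodic orbit, the flow can be put in the form $\partial_\theta+V$ on $S^1\times\RR^3$. We create a sink and a source of $V$, remove small balls around them, and glue the exit to the entrance. If the gluing preserves $\theta$, it acts transversally to the flow as a reflection in the radial direction, and this destroys the invariant cones. If it \emph{reverses} $\theta$, it acts almost as the identity, and the cones survive. This choice is not available for diffeomorphisms.

The reversal has a second effect: it changes the sign of the Euler number of a circle bundle. We may therefore replace $S^1\times\RR^3$ by a circle bundle with Euler numbers $1$ and $-1$ around the two punctures. When $V$ is slow, the curvature of this bundle is a small perturbation of the derivative of the flow. But its fibers are now null-homotopic.

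Several ingredients come from earlier work. Gluing the basin of an attracting orbit to that of a repelling one is the construction of Franks and Williams \cite{FW}, and B\'eguin, Bonatti and Yu \cite{BBY} performed it inside a single Anosov flow to get transitive examples. The principle that a gluing need only respect transversality, provided the orbits spend a long time in a hyperbolic region, is that of \cite{BGHP}. Slowing down near an orbit goes back to Katok \cite{Ka}, and was used for partially hyperbolic surgery by Gogolev \cite{Go}. Nontrivial principal bundles were used by Gogolev, Ontaneda and Rodriguez Hertz \cite{GORH} to obtain partially hyperbolic diffeomorphisms of simply connected manifolds, starting in dimension $6$. These are the closest results to ours. A different weak form of hyperbolicity for flows in dimension $4$ is studied in \cite{KV}.

\section{Partially hyperbolic flows}\label{s.results}

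Throughout, $M$ is a closed, connected, orientable $4$-manifold. Vector fields are $C^\infty$ unless stated otherwise.

\subsection{Definitions}

\begin{defi}
The flow $\phi_t$ of a nonvanishing vector field $X$ on $M$ is \emph{partially hyperbolic} if it preserves a continuous splitting $TM=E^u\oplus E^c\oplus E^s$, with $\dim E^u=\dim E^s=1$, such that for some $T>0$, every $x\in M$ and all unit vectors $v^\sigma\in E^\sigma(x)$,
\[
\|D\phi_Tv^s\|<\min\{1,\|D\phi_Tv^c\|\},\qquad
\|D\phi_Tv^u\|>\max\{1,\|D\phi_Tv^c\|\}.
\]
It is \emph{conservative} if it preserves a smooth volume form.
\end{defi}

Partial hyperbolicity is a $C^1$-open condition. The center bundle $E^c$ contains $X$, and the time one map is a partially hyperbolic diffeomorphism with three nontrivial bundles. The derivative of the return map of a periodic orbit has three distinct real eigenvalues. We call the orbit \emph{untwisted} if they are positive. This is automatic when the three bundles are orientable.

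\subsection{Surgery along a periodic orbit}

A \emph{surgery} on an embedded circle $\gamma\subset M$ replaces a tubular neighborhood $S^1\times D^3$ of $\gamma$ by $D^2\times S^2$. It depends on a choice between two framings. In both cases the new fundamental group is the quotient of $\pi_1(M)$ by the normal closure of $\gamma$.

\begin{thmintro}\label{teo.surgery}
Let $\gamma$ be an untwisted periodic orbit of a conservative partially hyperbolic flow on $M$, and let $U$ be a neighborhood of $\gamma$. There is a surgery $M_\gamma$ on $\gamma$ such that
\[
M'=M_\gamma\,\#\,(S^1\times S^3)
\]
carries a conservative partially hyperbolic flow. The manifold and the vector field are unchanged outside $U$, and the new flow has an untwisted null-homotopic periodic orbit.
\end{thmintro}

\subsection{Examples}

A closed manifold with a nonvanishing vector field has zero Euler characteristic. For the manifolds in the next statement, this is the only obstruction.

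\begin{thmintro}\label{teo.sphere}
The manifold $S^1\times S^3$ carries a conservative partially hyperbolic flow. More generally, the connected sum of $k$ copies of $S^1\times S^3$ and $l$ copies of $S^2\times S^2$ carries one if and only if $l=k-1$.
\end{thmintro}

We write $F_k$ for the free group of rank $k$.

\begin{thmintro}\label{teo.groups}
For every finitely presented group $G$ and every large enough $k$, there is a closed orientable $4$-manifold with fundamental group $G*F_k$ which carries a conservative partially hyperbolic flow.
\end{thmintro}

In particular, the fundamental group can have torsion or an unsolvable word problem. The free factor cannot simply be dropped, because $\chi(M)=0$ forces $b_1(M)\geq1$. The dimension is the smallest possible, because in dimension $3$ a partially hyperbolic flow is Anosov.

\begin{corintro}\label{cor.ergodic}
Every manifold carrying one of these flows, and in particular $S^1\times S^3$, carries a stably ergodic volume preserving partially hyperbolic diffeomorphism isotopic to the identity. It also carries a topologically mixing partially hyperbolic flow generated by a $C^1$ vector field.
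\end{corintro}

\begin{remark}
The return map to a global cross section of a partially hyperbolic flow is a partially hyperbolic diffeomorphism of a closed $3$-manifold. That manifold is aspherical by \cite{BI} (see also \cite[\S3]{BFP}), and then so is $M$. Our flow on $S^1\times S^3$ has a transverse $3$-sphere, but some orbits never meet it.
\end{remark}

We do not determine all the $4$-manifolds which carry conservative partially hyperbolic flows, since the surgery always produces a summand $S^1\times S^3$. When the bundles are orientable the manifold is parallelizable, so the following question remains.

\begin{quest}
Does every closed parallelizable $4$-manifold carry a conservative partially hyperbolic flow?
\end{quest}

\subsection{Organization of the paper}

In \S\ref{s.criterion} we give a cone criterion adapted to gluings. In \S\ref{s.sink} we construct a vector field in $\RR^3$ with a sink and a source, and in \S\ref{s.plug} we lift it to a circle bundle. Theorem \ref{teo.surgery} is proved in \S\ref{s.surgery}, and the other results in \S\ref{s.examples}.

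\section{A criterion for partial hyperbolicity}\label{s.criterion}

\subsection{The normal bundle}

Let $N=TM/\RR X$, and let $\Psi_t$ be the linear flow induced on $N$ by $D\phi_t$. We use the elementary properties of dominated splittings from \cite[Appendix B]{BDV}. In particular, a dominated splitting is determined by the dimensions of its bundles, and two dominated splittings are nested.

\begin{lemma}\label{l.normal}
The flow is partially hyperbolic if and only if $\Psi_t$ has a dominated splitting into line bundles $N=N^u\oplus N^c\oplus N^s$, with $N^u$ uniformly expanded and $N^s$ uniformly contracted.
\end{lemma}

\begin{proof}
A partially hyperbolic splitting projects to such a splitting of $N$.

Conversely, choose a metric with $\|X\|=1$. The preimage of $N^u$ in $TM$ is an invariant plane bundle. The flow is isometric on $\RR X$ and expands the quotient, so the graph transform gives an invariant complement $E^u$ to $\RR X$ in this plane bundle. Define $E^s$ in the same way, and let $E^c$ be the preimage of $N^c$. The cocycle on $E^c$ is triangular, so variation of constants gives
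\[
\|D\phi_t|_{E^c(x)}\|\leq C(1+t)\max_{0\leq\tau\leq t}\|\Psi_\tau|_{N^c(x)}\|
\leq C'(1+t)e^{-at}\|\Psi_t|_{N^u(x)}\|
\]
for some $a>0$. The second inequality uses domination on $[0,\tau]$ and expansion on $[\tau,t]$. Hence $E^u$ dominates $E^c$. Reversing time, $E^c$ dominates $E^s$.
\end{proof}

It follows that partial hyperbolicity is preserved by smooth time changes. So is conservativity: if $X$ preserves a volume form $m$ and $h>0$, then $hX$ preserves $m/h$.

\subsection{Admissible matrices}

The \emph{gap} of a diagonal matrix $\Lambda=\diag(\lambda_1,\lambda_2,\lambda_3)$ is
\[
g(\Lambda)=\min\{\lambda_1-\lambda_2,\ \lambda_2-\lambda_3,\ \lambda_1,\ -\lambda_3\}.
\]

\begin{defi}
A $3\times3$ matrix is \emph{admissible} if it can be written as $\Lambda+E$, where $\Lambda$ is diagonal, $g(\Lambda)>0$, and $|E_{ij}|<g(\Lambda)/20$ for all $i,j$.
\end{defi}

Admissible matrices form an open set, which is invariant under multiplication by positive numbers and under changes of sign of the coordinates. If $\varsigma$ exchanges the first and third coordinates, then $A$ is admissible if and only if $-\varsigma A\varsigma$ is. On a compact set of admissible matrices, the gaps can be chosen bounded away from $0$.

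By \emph{normal coordinates} we mean a continuous family of linear isomorphisms $N_x\to\RR^3$ such that the coordinates $\xi(t)$ of $\Psi_tv$, for $v\in N_x$, satisfy
\[
\dot\xi=A(\phi_t(x))\,\xi
\]
for a continuous matrix function $A$. We call $A$ the \emph{generator}. The three coordinates need only be defined locally up to sign, which affects nothing below.

For $\tau>0$ consider the cones
\[
\cC^u(\tau)=\{|\xi_2|,|\xi_3|\leq\tau|\xi_1|\},\qquad
\cC^s(\tau)=\{|\xi_1|,|\xi_2|\leq\tau|\xi_3|\}.
\]

\begin{defi}
An invertible matrix $L$ is an \emph{admissible jump} if
\begin{align*}
L\xi&\in\cC^u(1/2)\ \text{ and }\ |(L\xi)_1|\geq|\xi_1|&&\text{for all }\xi\in\cC^u(1),\\
L^{-1}\xi&\in\cC^s(1/2)\ \text{ and }\ |(L^{-1}\xi)_3|\geq|\xi_3|&&\text{for all }\xi\in\cC^s(1).
\end{align*}
\end{defi}

\begin{prop}\label{p.criterion}
Let $X$ be a nonvanishing vector field on $M$. Let $M^\circ$ be the compact manifold obtained by cutting $M$ along a closed, possibly empty, hypersurface transverse to $X$. Suppose that there are normal coordinates on $M^\circ$ whose generator is everywhere admissible. Suppose also that, whenever an orbit crosses the hypersurface, the coordinates change by an admissible jump. Then the flow is partially hyperbolic.
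\end{prop}

\begin{proof}
Write the generator at each point as $\Lambda+E$, with gap $g\geq g_0>0$. Suppose that $\xi\in\cC^u(1)$ is nonzero, and set $p_j=\xi_j/\xi_1$ for $j=2,3$. Each coordinate of $E\xi$ is at most $3g|\xi_1|/20$ in absolute value. Hence
\[
\frac d{dt}\log|\xi_1|\geq\frac g2,
\qquad\text{and}\qquad
\frac d{dt}|p_j|\leq-g|p_j|+\frac{6g}{20}\leq-\frac g5\quad\text{if }|p_j|\geq\frac12 .
\]
An orbit crosses the hypersurface finitely many times in a bounded time interval. So, for $T=3/g_0$, the map $\Psi_T$ sends $\cC^u(1)$ into $\cC^u(1/2)$, and on $\cC^u(1)$ it multiplies $|\xi_1|$ by at least $e^{3/2}$.

Let $K$ be the matrix of $\Psi_{nT}$ at some point, with singular values $\sigma_1\geq\sigma_2\geq\sigma_3$. By Birkhoff's theorem \cite{Bi}, projective maps sending $[-1,1]^2$ into $[-1/2,1/2]^2$ contract the Hilbert metric of the square by a uniform factor. Hence the lines in $K\cC^u(1)$ make angles at most $C\kappa^n$ with each other, for uniform constants $C$ and $\kappa<1$.

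Let $v_1,v_2$ be orthonormal vectors whose images are orthogonal, with lengths $\sigma_1,\sigma_2$. The vectors $e_1$, $e_1+v_1/4$ and $e_1+v_2/4$ lie in $\cC^u(1)$. Their images $w_0,w_1,w_2$ have length at most $2\sigma_1$, so
\[
\sigma_1\sigma_2/16=\|(w_1-w_0)\wedge(w_2-w_0)\|\leq12\,C\kappa^n\sigma_1^2 .
\]
Thus $\sigma_2/\sigma_1$ decays exponentially and $\sigma_1$ grows exponentially, both uniformly. Since $M^\circ$ is compact, the same holds for any continuous metric on $N$.

By \cite[Theorem A]{BG}, uniform exponential decay of $\sigma_2/\sigma_1$ for a continuous cocycle over a compact space is equivalent to the existence of a dominated splitting $N^u\oplus N^{cs}$ with $\dim N^u=1$. By uniqueness, this splitting is invariant under every $\Psi_t$. The norm of $\Psi_{nT}$ on $N^u$ is comparable to $\sigma_1$, so $N^u$ is uniformly expanded.

Reversing time gives a dominated splitting $N^{cu}\oplus N^s$ with $N^s$ a uniformly contracted line bundle. The two splittings are nested. Set $N^c=N^{cu}\cap N^{cs}$ and apply Lemma \ref{l.normal}.
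\end{proof}

\section{A vector field with a sink and a source}\label{s.sink}

In this section we work in $\RR^3$, with its standard volume form $dz$.

\subsection{Changing the linear part}

A divergence free vector field $Z$ on a ball centered at $0$ satisfies
\begin{equation}\label{eq.potential}
Z=\curl b,\qquad b(z)=\int_0^1 t\,Z(tz)\times z\,dt .
\end{equation}

\begin{lemma}\label{l.slow}
Let $\Lambda,\Lambda'$ be diagonal matrices with zero trace and positive gap, and let $R>0$. There is a divergence free vector field $Z$ on $\RR^3$, equal to $\Lambda z$ for $|z|\geq R$ and to $\Lambda'z$ near $0$, such that $DZ$ is everywhere admissible.
\end{lemma}

\begin{proof}
Choose a smooth path $\Lambda(\tau)$ in the segment between the two matrices, equal to $\Lambda'$ for $\tau\leq-1$ and to $\Lambda$ for $\tau\geq0$. Since $g$ is concave, the gaps along the path are bounded away from $0$. For $\delta>0$ put
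\[
Z=\tfrac13\curl\big((\Lambda(\tau(z))z)\times z\big),\qquad\tau(z)=\delta\log(|z|/R).
\]
By \eqref{eq.potential}, $Z$ has the required form for $|z|\geq R$ and near $0$. The first and second derivatives of $\Lambda(\tau(z))$ are $O(\delta/|z|)$ and $O(\delta/|z|^2)$. Hence $DZ=\Lambda(\tau(z))+O(\delta)$ uniformly, which is admissible for small $\delta$.
\end{proof}

\subsection{Statement of the construction}

Put $\Lambda_0=\diag(1,0,-1)$. We write $V\!\cdot h$ for the derivative of a function $h$ along a vector field $V$.

\begin{prop}\label{p.model}
There are a closed round ball $B$ centered at $0$ and disjoint smooth closed balls $B_-,B_+$ in its interior with the following properties. Put $S_\pm=\partial B_\pm$ and $\Sigma=B\smallsetminus\operatorname{int}(B_-\cup B_+)$. On $\Sigma$ there are a vector field $V$, a positive function $\rho$ and a positive diagonal matrix function $Q$, all smooth, such that:
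\begin{enumerate}
\item\label{i.outside} Near $\partial B$ we have $V=\Lambda_0z$, $\rho=1$ and $Q=I$.
\item\label{i.volume} The field $V$ preserves $\rho\,dz$. It leaves $\Sigma$ transversally along $S_-$, and enters $\Sigma$ transversally along $S_+$.
\item\label{i.generator} The matrix $A=Q\,DV\,Q^{-1}+(V\!\cdot Q)Q^{-1}$ is everywhere admissible.
\end{enumerate}
Moreover, there is an orientation preserving diffeomorphism $f\colon S_-\to S_+$, the spheres being oriented as the boundaries of $B_\pm$, such that:
\begin{enumerate}[resume]
\item\label{i.flux} The form $\omega=\iota_V(\rho\,dz)$ satisfies $f^*(\omega|_{S_+})=-\omega|_{S_-}$.
\item\label{i.jump} For $z\in S_-$, let $J_z$ be the linear map of $\RR^3$ which equals $Df$ on $T_zS_-$ and sends $V(z)$ to $-V(f(z))$. Then $Q(f(z))\,J_z\,Q(z)^{-1}$ is an admissible jump.
\end{enumerate}
\end{prop}

The rest of the section proves this proposition. The construction depends on one small parameter $r$. All other choices are made first, and the constants in the estimates do not depend on $r$.

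\subsection{The vector field}

Consider the matrices
\[
\Lambda_-=\diag(3,-1,-2),\qquad\Lambda_+=\diag(2,1,-3),\qquad\Delta=\diag(2,1,2).
\]
The points $z_\pm=(0,\pm1,0)$ are zeros of $\Lambda_0z$. Near $z_\pm$ we use the coordinates $y=z-z_\pm$. Applying Lemma \ref{l.slow} at both points gives a divergence free field $V_1$ with admissible derivative, equal to $\Lambda_0z$ outside a compact set and to $\Lambda_\pm y$ near $z_\pm$.

Define
\[
n(y)=(y_1^2+y_2^4+y_3^2)^{1/4},\qquad B_\pm(a)=\{z: n(z-z_\pm)\leq a\}.
\]
The derivative of $n$ along $\Delta y$ is $n$, and $\Delta$ has trace $5$. Hence $n^{-5}\Delta y$ is divergence free away from the origin. Fix $r_0\in(0,1)$ so that the balls $B_\pm(2r_0)$ are disjoint and $V_1=\Lambda_\pm y$ on them.

Let $H_\pm$ be the product of $n^{-5}$ with a nonnegative cutoff function which equals $1$ near $B_\pm(r_0)$ and is supported in the interior of $B_\pm(2r_0)$. Consider the vector field which is $\pm H_\pm\Delta y$ on $B_\pm(2r_0)$ and zero elsewhere. Its divergence is compactly supported in the connected open set $\RR^3\smallsetminus(B_-(r_0)\cup B_+(r_0))$. This divergence has zero integral, because the fluxes through the two spheres are opposite. It is therefore the divergence of a field with compact support in that open set. Subtracting this field, we obtain a divergence free field $W$ on $\RR^3\smallsetminus\{z_-,z_+\}$, with bounded support, such that
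\[
W=\pm n^{-5}\Delta y\quad\text{on }B_\pm(r_0).
\]
Choose $B$ so that its interior contains $B_\pm(2r_0)$ and the supports of $W$ and $V_1-\Lambda_0z$.

For small $r>0$ we set
\[
\eps=r^{7/2},\qquad B_\pm=B_\pm(r),\qquad\rho=1+\eps(H_-+H_+),\qquad V=\frac{V_1+\eps W}{\rho}.
\]
Then $\dv(\rho V)=0$. Since $\Lambda_-y=-\Delta y+5y_1e_1$ and $\Lambda_+y=\Delta y-5y_3e_3$, we have
\begin{equation}\label{eq.local}
V=-\Delta y+\frac{5y_1}\rho\,e_1\ \text{ on }B_-(r_0),\qquad
V=\Delta y-\frac{5y_3}\rho\,e_3\ \text{ on }B_+(r_0),
\end{equation}
where $\rho=1+\eps n^{-5}$. The second formula is obtained from the first by applying $\varsigma$ and reversing time. On $B_-(r_0)$,
\begin{equation}\label{eq.radial}
V\!\cdot\log n=-1+\frac{5y_1^2}{2\rho n^4}\in\Big[-1,\,-1+\frac5{2\rho}\Big].
\end{equation}
On $S_\pm$ we have $\rho=1+r^{-3/2}$. So \ref{i.volume} holds for small $r$.

\subsection{The weights}

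Choose a smooth function $\beta\colon(0,\infty)\to[0,2]$, equal to $2$ near $0$ and to $0$ on $[r_0/2,\infty)$. Put
\[
k(n)=\exp\Big(-\int_n^\infty\beta(t)\,\frac{dt}t\Big).
\]
Then $k\leq1$, and there is $C_0$ such that $k(n)\leq C_0n^2$, with equality for small $n$. Define $w_\pm=k(n)(1+\eps H_\pm)$ on $B_\pm(2r_0)$ and $w_\pm=1$ elsewhere. Set
\[
Q=\diag(w_-,1,w_+).
\]
Item \ref{i.outside} is now clear.

\begin{lemma}
Item \ref{i.generator} holds for small $r$.
\end{lemma}

\begin{proof}
Outside $B_-(r_0)\cup B_+(r_0)$, we have $V\to V_1$ and $Q\to I$ in the $C^1$ topology as $r\to0$. There $A$ converges uniformly to $DV_1$, whose values form a compact set of admissible matrices.

By the symmetry noted after \eqref{eq.local}, it remains to consider $\Sigma\cap B_-(r_0)$. There $Q=\diag(k\rho,1,1)$, and \eqref{eq.local} gives
\[
A=\begin{pmatrix}A_{11}&A_{12}&A_{13}\\0&-1&0\\0&0&-2\end{pmatrix}.
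\]
The equation $\dv(\rho V)=0$ says that $(DV)_{11}+V\!\cdot\log\rho=3$. Using \eqref{eq.radial},
\[
A_{11}=3+V\!\cdot\log k=3+\beta(n)\,V\!\cdot\log n\geq1 .
\]
Thus the diagonal part of $A$ has gap $1$. For $j=2,3$,
\[
A_{1j}=k\rho\,\partial_j\Big(\frac{5y_1}\rho\Big)=25\,k\,\frac{\eps n^{-5}}\rho\,y_1\,\partial_j\log n .
\]
We have $|y_1|,|y_3|\leq n^2$ and $|y_2|\leq n\leq1$, so $|y_1\partial_j\log n|\leq1$. Therefore
\[
|A_{1j}|\leq25\min\{C_0n^2,\ \eps n^{-5}\}.
\]
The first term in the minimum is at most $C_0r$ if $n\leq r^{1/2}$, and the second is at most $r$ otherwise. So $A_{1j}=O(r)$ uniformly, and $A$ is admissible for small $r$.
\end{proof}

\subsection{Matching the two spheres}

\begin{lemma}
For small $r$ there is an orientation preserving diffeomorphism $f\colon S_-\to S_+$ which satisfies \ref{i.flux} and \ref{i.jump}.
\end{lemma}

\begin{proof}
Identify both spheres with $S=\{n=1\}$ by means of the dilation $\delta_r=\diag(r^2,r,r^2)$ in the coordinates $y$. This dilation has determinant $r^5$ and commutes with diagonal matrices. On $S$ consider the forms
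\[
\omega_0=\iota_{\Delta y}\,dy,\qquad\omega_\pm=\iota_{\Lambda_\pm y}\,dy .
\]
The first is an area form. The other two have zero integral, because $\Lambda_\pm$ has zero trace. Put $\eta=r^5/\eps=r^{3/2}$. Since $\omega=\iota_{V_1+\eps W}\,dz$, the restriction of $\omega$ to $S_\pm$ becomes
\[
r^5\omega_\pm\pm\eps\,\omega_0=\pm\eps(\omega_0\pm\eta\,\omega_\pm).
\]
The area forms $\omega_0+\eta\omega_+$ and $\omega_0-\eta\omega_-$ differ by $\eta$ times a fixed exact form. Moser's argument \cite{Mo} gives a diffeomorphism $f$ of $S$, which is $O(\eta)$-close to the identity in the $C^1$ topology, such that
\[
f^*(\omega_0+\eta\,\omega_+)=\omega_0-\eta\,\omega_- .
\]
Viewed as a map $S_-\to S_+$, it satisfies \ref{i.flux}.

On the two spheres $1/\rho\leq\eta$. By \eqref{eq.local}, in the dilated coordinates both $V(z)$ and $-V(f(z))$ are equal to $-\Delta y+O(\eta)$. As $\Delta y$ is transverse to $S$, the matrix of $J_z$ in these coordinates is $I+O(\eta)$. Conjugation by $\delta_r$ multiplies each entry by at most $1/r$. Hence, in the original coordinates,
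\begin{equation}\label{eq.jump}
J_z=I+O(r^{1/2}).
\end{equation}

Put $w=C_0r^2(1+r^{-3/2})=O(r^{1/2})$. For small $r$ we have $Q=\diag(w,1,1)$ on $S_-$ and $Q=\diag(1,1,w)$ on $S_+$. The matrix in \ref{i.jump} and its inverse are
\[
L=\diag(1,1,w)\,J_z\,\diag(w^{-1},1,1),\qquad
L^{-1}=\diag(w,1,1)\,J_z^{-1}\,\diag(1,1,w^{-1}).
\]
By \eqref{eq.jump},
\[
L\xi=\frac{\xi_1}w\big(e_1+O(r^{1/2})\big)\ \text{ on }\cC^u(1),\qquad
L^{-1}\xi=\frac{\xi_3}w\big(e_3+O(r^{1/2})\big)\ \text{ on }\cC^s(1).
\]
So $L$ is an admissible jump for small $r$.
\end{proof}

This completes the proof of Proposition \ref{p.model}. From now on $r$ is fixed.

\section{Lifting to a circle bundle}\label{s.plug}

\subsection{The bundle and the gluing map}

View $\RR^3$ as a subset of $S^3$. The complement of the interiors of $B_-$ and $B_+$ in $S^3$ is diffeomorphic to $S^2\times[0,1]$. Over it we take the Hopf bundle $S^3\times[0,1]\to S^2\times[0,1]$, with structure group $\RR/\ZZ$. Fix a trivialization over a neighborhood of the ball $S^3\smallsetminus\operatorname{int}B$, with fiber coordinate $\theta$.

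Let $\pi\colon P\to\Sigma$ be the restriction of this bundle to $\Sigma$, and let $R$ be the generator of the circle action. Put $P_\pm=\pi^{-1}(S_\pm)$. These are $3$-spheres.

With the orientations of Proposition \ref{p.model}, the bundles $P_-\to S_-$ and $P_+\to S_+$ have opposite Euler numbers. Reversing the circle action changes the sign of the Euler number. Hence $f$ lifts to a diffeomorphism
\[
F\colon P_-\to P_+\qquad\text{with}\qquad F_*R=-R .
\]
Choose a connection form $\alpha$ on $P$ which equals $d\theta$ near $\pi^{-1}(\partial B)$ and satisfies
\begin{equation}\label{eq.connection}
F^*(\alpha|_{P_+})=-\alpha|_{P_-}.
\end{equation}
This is possible because $-F^*$ takes connections on $P_+$ to connections on $P_-$, and connections given on the boundary extend. Write $d\alpha=\pi^*\Omega$.

For $\mu>0$ define
\[
X_\mu=R+\mu\widetilde V,
\]
where $\widetilde V$ is the horizontal lift of $V$. This field does not vanish, and it equals $\partial_\theta+\mu\Lambda_0z$ near $\pi^{-1}(\partial B)$. It leaves $P$ transversally along $P_-$ and enters transversally along $P_+$.

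Let $P'$ be obtained from $P$ by gluing $P_-$ to $P_+$ with $F$. We give $P'$ the smooth structure defined by the flow collars of $P_\pm$, so that $X_\mu$ descends to a smooth vector field on $P'$.

\subsection{Volume and cones}

\begin{lemma}\label{l.volume}
The volume form $m=\alpha\wedge\pi^*(\rho\,dz)$ descends to a smooth volume form on $P'$ which is preserved by $X_\mu$.
\end{lemma}

\begin{proof}
We have $\iota_{X_\mu}m=\pi^*(\rho\,dz)-\mu\,\alpha\wedge\pi^*\omega$. This form is closed, since $d\omega=0$ and $\Omega\wedge\omega=0$ on the $3$-manifold $\Sigma$. Its restriction to $P_\pm$ is $-\mu\,\alpha\wedge\pi^*\omega$. By \eqref{eq.connection} and Proposition \ref{p.model}\ref{i.flux}, the map $F$ changes the sign of both factors, so it matches the two restrictions. In the flow collars, $m$ is the product of $dt$ with these restrictions. The lemma follows.
\end{proof}

The linear map
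\[
v\longmapsto\zeta(v)=D\pi(v)-\mu\,\alpha(v)\,V\in\RR^3
\]
has kernel $\RR X_\mu$. We take $\xi=Q\zeta$ as normal coordinates on $P$.

\begin{lemma}\label{l.cones}
For small $\mu$, the generator of these coordinates is everywhere admissible. Crossing from $P_-$ to $P_+$ changes them by an admissible jump.
\end{lemma}

\begin{proof}
Let $v(t)$ be a tangent vector transported by the flow of $X_\mu$. Since $X_\mu$ projects to $\mu V$, both $D\pi(v)$ and $V$ solve the linear equation with matrix $\mu\,DV$ along the orbit. Since $\alpha(X_\mu)=1$,
\[
\frac d{dt}\alpha(v)=d\alpha(X_\mu,v)=\mu\,\Omega(V,D\pi(v))=\mu\,\Omega(V,\zeta).
\]
It follows that
\[
\dot\zeta=\mu\,DV\,\zeta-\mu^2\,\Omega(V,\zeta)\,V .
\]
The generator for $\xi=Q\zeta$ is therefore $\mu(A+O(\mu))$, with $A$ as in Proposition \ref{p.model}\ref{i.generator}. The objects $V$, $Q$ and $\Omega$ do not depend on $\mu$, and $\Sigma$ is compact. So the generator is admissible for small $\mu$.

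Along $P_\pm$ the normal bundle is identified with $TP_\pm$, and the crossing is given by $DF$. By \eqref{eq.connection}, $DF$ preserves horizontal vectors, and on them it acts on $\zeta$ as $Df$. The vector $R$ over $z\in S_-$ has $\zeta=-\mu V(z)$, and its image $-R$ has $\zeta=\mu V(f(z))$. Thus the crossing acts on $\zeta$ as $J_z$. We conclude by Proposition \ref{p.model}\ref{i.jump}.
\end{proof}

\begin{remark}
A gluing which preserved $R$ would send $V(z)$ to $+V(f(z))$. Then $J_z$ would be close to a reflection instead of the identity. So the reversal of the fibers is needed both for the cones and for the Euler numbers.
\end{remark}

\section{The surgery. Proof of Theorem \ref{teo.surgery}}\label{s.surgery}

\subsection{Preparing a neighborhood of the orbit}

For a vector field $\partial_\theta+Z(z)$ on $\RR/\ZZ\times\RR^3$, we call $v\mapsto v_z-d\theta(v)Z$ the \emph{standard} normal coordinates, where $v_z$ is the component of $v$ in $\RR^3$. Their generator is $DZ$.

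\begin{lemma}\label{l.prepare}
Let $X$, $\gamma$ and $U$ be as in Theorem \ref{teo.surgery}, and let $\mu>0$. After modifying $X$ and its invariant volume form inside $U$, we obtain a conservative flow with the following properties.
\begin{enumerate}
\item It has normal coordinates on $M$ whose generator is everywhere admissible.
\item In a tube around $\gamma$ with coordinates $(\theta,z)$, the vector field is $\partial_\theta+\mu\Lambda_0z$, the volume form is $d\theta\wedge dz$, and the normal coordinates are standard.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Linearization.} Take tubular coordinates $(\theta,z)\in\RR/\ZZ\times\RR^3$ with $\gamma=\{z=0\}$. After a time change supported in $U$, we may assume that $d\theta(X)=1$ near $\gamma$. Replace $z_1$ by the integral, from $0$ to $z_1$, of the density of the invariant volume. The volume form becomes $d\theta\wedge dz$, and
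\[
X=\partial_\theta+Z(\theta,z),\qquad Z(\theta,0)=0,\qquad\dv_zZ=0 .
\]
The orbit is untwisted, so by Floquet's theorem a periodic linear change of $z$, of determinant $1$, makes $D_zZ(\theta,0)$ a constant diagonal matrix $\Lambda$ with decreasing entries. This matrix has zero trace, and it has positive gap by partial hyperbolicity.

By \eqref{eq.potential}, $Z-\Lambda z=\curl_zb$, where $b$ is smooth and $b=O(|z|^3)$. Let $\chi_\delta(z)=\chi(|z|/\delta)$, where $\chi$ is a cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Subtracting $\curl_z(\chi_\delta b)$ from $X$ preserves the volume, and is a perturbation of size $O(\delta)$ in the $C^1$ topology. For small $\delta$ the flow remains partially hyperbolic. We may thus assume that $X=\partial_\theta+\Lambda z$ near $\gamma$.

\emph{Global normal coordinates.} Fix a smooth metric on $N$ and a large integer $T$. On each of the line bundles $N^u,N^c,N^s$, define a new norm by
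\[
\log\|v\|'=\frac1T\int_0^T\log\|\Psi_tv\|\,dt .
\]
The unit vectors for these norms define normal coordinates. Their generator $A$ is diagonal, with entries $\frac1T\log\|\Psi_T|_{N^\sigma(x)}\|$. For large $T$ it has positive gap everywhere.

Along $\gamma$ we have $A=\Lambda$, and the three line bundles are the coordinate axes. So along $\gamma$ the new coordinates differ from the standard ones by a constant diagonal matrix. Multiplying the three norms by constants, we arrange that they agree along $\gamma$.

Near $\gamma$, the new coordinates are the standard ones multiplied by a continuous matrix function $K$. It is differentiable along the flow, and $X\!\cdot K=AK-K\Lambda$. Thus $K\to I$ and $X\!\cdot K\to0$ as $z\to0$. Replace $K$ by
\[
K_\delta=I+(1-\chi_\delta)(K-I).
\]
The function $X\!\cdot\chi_\delta$ is bounded independently of $\delta$. Hence the new generator $(X\!\cdot K_\delta+K_\delta\Lambda)K_\delta^{-1}$ is uniformly close to $\Lambda$ on $\{|z|\leq2\delta\}$ when $\delta$ is small. We now have normal coordinates with admissible generator which are standard on $\{|z|\leq\delta\}$.

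\emph{Slowing down.} Inside this last tube, replace $\Lambda z$ by the field of Lemma \ref{l.slow} with $\Lambda'=\mu\Lambda_0$, and use the standard normal coordinates of the new vector field. Their generator is admissible by that lemma.
\end{proof}

\subsection{The new flow}

Fix $\mu$ as in Lemma \ref{l.cones}, and then apply Lemma \ref{l.prepare}. The field $\partial_\theta+\mu\Lambda_0z$ is invariant under homotheties of $z$, which multiply the volume form and the standard normal coordinates by constants. So, after rescaling, we may assume that the tube of Lemma \ref{l.prepare} contains $\RR/\ZZ\times B$. Define
\[
M^\circ=\big(M\smallsetminus(\RR/\ZZ\times\operatorname{int}B)\big)\cup P,\qquad
M'=\big(M\smallsetminus(\RR/\ZZ\times\operatorname{int}B)\big)\cup P',
\]
using the chosen trivialization over $\partial B$. By Proposition \ref{p.model}\ref{i.outside}, the vector fields, the volume forms and the normal coordinates match near $\RR/\ZZ\times\partial B$.

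The resulting flow on $M'$ is conservative by Lemma \ref{l.volume}. By Lemmas \ref{l.cones} and \ref{l.prepare} it satisfies the hypotheses of Proposition \ref{p.criterion}, so it is partially hyperbolic.

\subsection{The new manifold}

Let $\widehat M$ be obtained from $M^\circ$ by filling $P_-$ and $P_+$ with $4$-balls. By construction, $P$ is the complement in $S^3\times[0,1]$ of a tubular neighborhood of a fiber. After the two balls are added, it becomes the complement of a tubular neighborhood of a circle in $S^4$. Every circle in $S^4$ is unknotted, so this complement is $D^2\times S^2$. It is attached to the rest of $M$ through an identification of the tubular neighborhoods of that circle and of $\gamma$. By uniqueness of tubular neighborhoods, $\widehat M$ is a surgery $M_\gamma$ on $\gamma$, for one of the two framings.

The manifold $M'$ is obtained from $M_\gamma$ by removing two balls and identifying their boundary spheres. It is orientable, because it carries a volume form. By Cerf's theorem \cite{Ce}, every orientation preserving diffeomorphism of $S^3$ is isotopic to the identity. Hence $M'$ is diffeomorphic to $M_\gamma\#(S^1\times S^3)$.

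Finally, a point $(0,z_2,0)$ of $\partial B$ is a zero of $V$. The fiber over it is a periodic orbit with eigenvalues $e^\mu,1,e^{-\mu}$. It is homotopic in $P$ to a fiber contained in the sphere $P_-$, so it is null-homotopic. This proves Theorem \ref{teo.surgery}.\qed

\section{On the examples obtained by surgery}\label{s.examples}

\subsection{Proof of Theorem \ref{teo.sphere}}

We use the homotopy spheres of Cappell and Shaneson \cite{CS}. For $m\in\ZZ$, consider the automorphism of $\TT^3$ given by
\[
A_m=\begin{pmatrix}0&1&0\\0&1&1\\1&0&m+1\end{pmatrix}.
\]

\begin{teo}[Aitchison--Rubinstein \cite{AR}, Akbulut \cite{Ak}; see also Gompf \cite{Gom}]\label{teo.CS}
Surgery on the zero section of the mapping torus of $A_m$, with either framing, gives a manifold diffeomorphic to $S^4$.
\end{teo}

The characteristic polynomial of $A_4$ is $t^3-6t^2+5t-1$. It is negative at $0$ and $1$, and positive at $1/2$ and $6$. So $A_4$ has one eigenvalue in each of the intervals $(0,1/2)$, $(1/2,1)$ and $(1,6)$. Its suspension flow is conservative and partially hyperbolic, and the zero section is an untwisted periodic orbit. By Theorems \ref{teo.surgery} and \ref{teo.CS}, there is a conservative partially hyperbolic flow on
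\[
S^4\#(S^1\times S^3)=S^1\times S^3,
\]
and it has an untwisted null-homotopic periodic orbit.

Suppose now that $M$ has a conservative partially hyperbolic flow with such an orbit $\gamma$. In dimension $4$ homotopic circles are isotopic, so $\gamma$ can be isotoped into a ball. Hence $M_\gamma=M\#E$, where $E$ is one of the two $S^2$-bundles over $S^2$. The tangent bundle of the manifold $M'$ of Theorem \ref{teo.surgery} is a sum of line bundles, by Lemma \ref{l.normal}. It is therefore trivial over the complement of a ball in $E$, which is simply connected. So $E$ is spin, and $E=S^2\times S^2$. Thus
\[
M'=M\#(S^2\times S^2)\#(S^1\times S^3),
\]
and the new flow again has an untwisted null-homotopic periodic orbit. By induction we obtain all the cases $l=k-1$.

Conversely, the connected sum in the statement has Euler characteristic $2-2k+2l$, which must vanish.\qed

\subsection{Proof of Theorem \ref{teo.groups}}

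Write $G=\langle a_1,\dots,a_p\mid r_1,\dots,r_q\rangle$ with $p\geq2$. Let $S$ be a closed oriented hyperbolic surface of genus $p$, with standard generators $a_1,b_1,\dots,a_p,b_p$. View each $r_j$ as an element of $\pi_1(S)$. Consider the conjugacy classes of
\begin{equation}\label{eq.classes}
b_1,\dots,b_p,\qquad[a_1,b_1],\qquad r_1b_1,\dots,r_qb_1,\qquad b_1^{-1},
\end{equation}
and discard repetitions. None of them is trivial or a proper power. Indeed, $[a_1,b_1]$ is represented by an essential simple closed curve, and the others are primitive in homology. The class of $b_1^{-1}$ differs in homology from all the rest. So these classes determine distinct periodic orbits of the geodesic vector field $X_0$ on $T^1S$, each traversed once.

Choose a smooth function $\psi\colon T^1S\to\RR$ whose integral is $1$ along the orbit of $b_1^{-1}$ and $0$ along the others. On $M=T^1S\times\RR/\ZZ$, with circle coordinate $x$, consider
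\[
X=X_0+\psi\,\partial_x .
\]
This field preserves the product volume. Let $U^\pm$ be the unstable and stable horocyclic vector fields. In the frame $(U^+,c\,\partial_x,U^-)$ of the normal bundle, the generator is $\diag(1,0,-1)+O(1/c)$, which is admissible for a large constant $c$. By Proposition \ref{p.criterion}, the flow is partially hyperbolic. Each of the chosen orbits lifts to an untwisted periodic orbit of $X$ with the same period.

We claim that killing these lifts turns $\pi_1(M)=\pi_1(T^1S)\times\ZZ$ into $G$. Let $h$ be the central class of the fiber of $T^1S$, and let $x$ also denote the generator of the last factor. The geodesic $[a_1,b_1]$ bounds a one-holed torus, which has Euler characteristic $-1$. By the Poincar\'e--Hopf theorem, the corresponding orbit is conjugate to
\[
[\tilde a_1,\tilde b_1]\,h^{\pm1},
\]
where $\tilde a_1,\tilde b_1$ are any lifts of $a_1,b_1$ to $\pi_1(T^1S)$. The orbit of $b_1$ kills one such lift $\tilde b_1$. Hence $h$ is killed, and we are left with a quotient of $\pi_1(S)\times\ZZ$. In it, the orbits give the relations \eqref{eq.classes}, except that the last one becomes $b_1^{-1}x$. These relations kill $x$ and all the $b_i$, and impose the $r_j$ on the free group generated by the $a_i$. This proves the claim.

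Apply Theorem \ref{teo.surgery} to these orbits one after the other, in pairwise disjoint neighborhoods. Each step kills one orbit and adds a free factor $\ZZ$. If there are $k_0$ orbits, the resulting fundamental group is $G*F_{k_0}$. Further surgeries on null-homotopic orbits give $G*F_k$ for every $k\geq k_0$.\qed

\subsection{Proof of Corollary \ref{cor.ergodic}}

By Avila, Crovisier and Wilkinson \cite{ACW}, stable ergodicity is $C^1$-dense among the $C^2$ volume preserving partially hyperbolic diffeomorphisms of a closed connected manifold. We apply this to the time one map of the flow.

By Bessa \cite{Be}, on a closed connected manifold of dimension at least $3$, a $C^1$-generic divergence free vector field generates a topologically mixing flow. Since partial hyperbolicity is $C^1$-open, this gives the second assertion.\qed

\end{document}
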